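\documentclass{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition*}{Definition}
\newtheorem*{example*}{Example}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\dc}{\mathrm{d}^c}
\newcommand{\ddc}{\mathrm{d}\mathrm{d}^c}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\title{Kleiman's criterion on weakly complete K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\small\textsc{Abstract.} We prove that a closed real $(1,1)$-form on a weakly complete K\"ahler manifold is $\ddc$-cohomologous to a K\"ahler form if and only if it is positive on every nonzero compactly supported closed positive current of bidimension $(1,1)$. This extends the criteria of Kleiman and Demailly--P\u{a}un beyond compact manifolds. It follows that the positivity of a line bundle depends only on its real Chern class, although the $\ddc$-lemma fails in this setting. The proof rests on a Morse inequality whose constant depends only on the dimension. The regularization results that we need are collected in an appendix.
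\end{abstract}

\section{Introduction}
\subsection*{Motivation from projective geometry}
By Kleiman's criterion \cite{Kle66}, a line bundle on a projective manifold is ample exactly when it is positive on the nonzero elements of the closed cone of curves. Demailly and P\u{a}un \cite{DP04} determined the K\"ahler cone of an arbitrary compact K\"ahler manifold. In its dual form, their theorem says that a $(1,1)$-class is K\"ahler exactly when it is positive on the nonzero closed positive currents of bidimension $(1,1)$.

A complex manifold is \emph{weakly complete} if it has a continuous plurisubharmonic exhaustion function. Compact manifolds, Stein manifolds, manifolds proper over a Stein space, and connected commutative complex Lie groups are all of this kind. Much of the theory of positive line bundles extends to them. For instance, when the exhaustion is smooth, Takayama \cite{Tak98a} proved that a positive line bundle yields an embedding into a projective space. This raises the problem of recognizing positive line bundles, and more generally K\"ahler classes, by a numerical condition.

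Two things stand in the way. First, there may be no compact subvarieties to test against. Second, Kazama and Takayama \cite{KT99}, answering a question of Nakano, showed that the $\ddc$-lemma fails on weakly complete K\"ahler manifolds. So a K\"ahler form representing the Chern class of a line bundle need not be the curvature of a metric on it, and it is not even clear that positivity is a topological property.

\subsection*{Positive cycles}
The test objects will be the following currents, which are the complex cycles of Sullivan \cite{Sul76}.

\begin{definition*}
A \emph{positive cycle} on a complex manifold $X$ is a compactly supported closed positive current of bidimension $(1,1)$.
\end{definition*}

If $T$ is a positive cycle and $\alpha$ is a closed real $2$-form, then $\langle T,\alpha\rangle$ depends only on the class of $\alpha$ in $\mathrm{H}^2(X,\R)$.

\begin{example*}[\ref{quasi-tori}]
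Let $\omega$ be a K\"ahler form on $X$. A compact analytic subset $Z$ of pure dimension $p\geq 1$ defines the positive cycle $[Z]\wedge\omega^{p-1}$. Not every positive cycle comes from a subvariety. The quotient of $(\C^\times)^2$ by the subgroup generated by $(2,3)$ is a weakly complete K\"ahler surface without compact curves. It contains a real $3$-torus foliated by complex curves, and the Haar measure of this torus defines a nonzero positive cycle. Thus the trivial line bundle is not positive, although no subvariety detects this.
\end{example*}

\subsection*{A numerical criterion}
Our main result is that positive cycles are the only obstruction.

\begin{maintheorem}[\ref{main}]\label{thm A}
Let $X$ be a weakly complete K\"ahler manifold and let $\alpha$ be a smooth closed real $(1,1)$-form on $X$. There exists a smooth function $\varphi$ such that $\alpha+\ddc\varphi$ is a K\"ahler form if and only if $\langle T,\alpha\rangle>0$ for every nonzero positive cycle $T$.
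\end{maintheorem}

\begin{proof}[Sketch of the proof]
By Sullivan's duality, the hypothesis provides a $1$-form $\lambda$ such that the $(1,1)$-part of $\alpha+\dd\lambda$ dominates a K\"ahler form $\omega$ on a given compact set. We have to replace $\dd\lambda$ by a form $\ddc\varphi$. We do so by lowering $t$ in the family $\alpha+t\omega$, in steps of a fixed size.

Suppose that $\theta$ is a K\"ahler form $\ddc$-cohomologous to $\alpha+t\omega$, with $t\geq0$. We first look for a singular potential $\psi$ with $\theta+\ddc\psi\geq\omega/(8n)$, where $n=\dim X$. On a compact manifold, the method of Chiose \cite{Chi16} and Popovici \cite{Pop16} produces such potentials from Lamari's duality \cite{Lam99} and from solutions $u$ of Monge--Amp\`ere equations. It relies on the fact that the mass of $(\theta+\ddc u)^{n-1}\wedge\omega$ does not depend on $u$, which is false on an open manifold. Instead, we solve a Dirichlet problem whose solution is forced to be very negative on the region of interest, and we use the solution itself as a cut-off function. The error created by $\lambda$ is then absorbed by the total Monge--Amp\`ere mass. This is Proposition~\ref{morse}.

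The same inequality holds on a resolution of any analytic subset. An induction on the dimension, as in \cite{DP04}, then removes the singularities of $\psi$. Finally, the exhaustion function allows us to glue the potentials obtained on larger and larger compact sets.
\end{proof}

For compact $X$, Theorem~\ref{thm A} is the theorem of Demailly and P\u{a}un; the case of surfaces goes back to Buchdahl \cite{Buc99} and Lamari \cite{Lam99}. On strongly pseudoconvex manifolds, positivity is decided on the exceptional set, as in Grauert's work \cite{Gra62}. Weak completeness cannot be dropped, since the criterion fails on $\C^2\setminus\{0\}$; see Example~\ref{punctured plane}.

\subsection*{Positivity of line bundles}
The condition in Theorem~\ref{thm A} involves only the de Rham class of $\alpha$, while the conclusion concerns its Bott--Chern class. Hence the failure of the $\ddc$-lemma has no effect on positivity.

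\begin{maintheorem}[\ref{line bundles}]
A holomorphic line bundle $L$ on a weakly complete K\"ahler manifold $X$ is positive if and only if $c_1(L)\in\mathrm{H}^2(X,\R)$ is positive on the nonzero positive cycles. In particular, the tensor product of a positive line bundle and a topologically trivial one is positive.
\end{maintheorem}

For quasi-abelian varieties, the passage from the Chern class to a positive metric was studied by Takayama \cite{Tak98b}, using the group structure.

\subsection*{Comparison with pluriharmonic currents}
The Hahn--Banach theorem gives a criterion for positivity near a compact set on any complex manifold. Its test objects are the positive currents $T$ with $\ddc T=0$, as in the work of Harvey and Lawson \cite{HL83} and of Sibony \cite{Sib18}. These form a larger class than the positive cycles, and a priori they do not pair with de Rham cohomology. On weakly complete K\"ahler manifolds, closed $(1,1)$-forms cannot tell the two classes apart.

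\begin{maintheorem}[\ref{pluriharmonic}]
Let $T$ be a compactly supported positive current of bidimension $(1,1)$ on a weakly complete K\"ahler manifold, with $\ddc T=0$. There exists a positive cycle $T'$ such that $\langle T,\alpha\rangle=\langle T',\alpha\rangle$ for every closed real $(1,1)$-form $\alpha$.
\end{maintheorem}

The K\"ahler hypothesis is used to start the descent in $t$, and we make no claim without it.

\section{Positive currents on weakly complete manifolds}
\subsection{Conventions and duality}

Manifolds are second countable and of pure dimension, but need not be connected. Differential forms are smooth. We put $\dc=\frac i2(\bar\partial-\partial)$, so that $\ddc u=i\partial\bar\partial u$ and $\dd u\wedge\dc u=i\partial u\wedge\bar\partial u$. The $(1,1)$-part of a real $2$-form $\eta$ is written $\eta^{1,1}$.

Given a continuous plurisubharmonic exhaustion $\rho\colon X\to\R$, we write
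\[X_c=\{\rho<c\}\qquad\text{and}\qquad K_c=\{\rho\leq c\}.\]
The set $K_c$ is compact, and $X_c$ is weakly complete, with exhaustion $-\log(c-\rho)$. A manifold with a proper holomorphic map to a weakly complete manifold is weakly complete.

A function is \emph{quasi-plurisubharmonic} if it is locally the sum of a smooth function and a locally integrable plurisubharmonic one. Given a real $(1,1)$-form $\beta$, a continuous function $u$ is \emph{strictly $\beta$-plurisubharmonic} if the current $\beta+\ddc u$ locally dominates a Hermitian form. This property is stable under finite maxima.

\begin{definition}
Let $K$ be a compact subset of a complex manifold $X$. A closed real $(1,1)$-form $\beta$ is \emph{K\"ahler near $K$} if there exists $\varphi\in C^\infty(X,\R)$ such that $\beta+\ddc\varphi>0$ at every point of $K$.
\end{definition}

By Lemma~\ref{richberg} and a cut-off, it is enough to find a continuous strictly $\beta$-plurisubharmonic function on a neighborhood of $K$. The numerical hypothesis will enter only through the following lemma.

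\begin{lemma}[Sullivan]\label{duality}
Let $K$ be a compact subset of a complex manifold $X$ and let $\alpha$ be a real $(1,1)$-form. Suppose that $\langle T,\alpha\rangle>0$ for every nonzero positive cycle $T$ supported in $K$. Then there exists a real $1$-form $\lambda$ on $X$ such that $(\alpha+\dd\lambda)^{1,1}>0$ at every point of $K$.
\end{lemma}

\begin{proof}
Consider the Banach space of continuous sections over $K$ of the bundle of real $(1,1)$-forms. The positive definite sections form an open convex cone. Suppose that this cone does not meet the affine subspace of the sections $(\alpha+\dd\lambda)^{1,1}$. The Hahn--Banach theorem then gives a nonzero continuous functional $T$ that is nonnegative on the cone and nonpositive on the affine subspace. Thus $T$ is a positive current supported in $K$, it vanishes on exact forms, and $\langle T,\alpha\rangle\leq0$. This contradicts the hypothesis.
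\end{proof}

\subsection{A mass estimate}

Let $M$ be a complex manifold of dimension $p\geq1$ with a K\"ahler form $\theta$. For a smooth function $u$, we abbreviate $\theta_u=\theta+\ddc u$. The following lemma replaces the invariance of intersection numbers on a compact manifold.

\begin{lemma}\label{mass}
Let $D\Subset M$ be a smoothly bounded domain, and let $u\in C^\infty(\overline D)$ satisfy $u|_{\partial D}=0$ and $\theta_u>0$. Put $N=\int_D\theta_u^p$. Given $\sigma>0$, let $g$ be the Lipschitz function equal to $\min(1,\max(0,-u/\sigma))$ on $D$ and to $0$ elsewhere. Then, for $S=\theta_u^k\wedge\theta^{p-1-k}$ with $0\leq k\leq p-1$,
\[\int_{\{u<0\}}\theta\wedge S\leq N\qquad\text{and}\qquad\int_M\dd g\wedge\dc g\wedge S\leq\frac N\sigma.\]
\end{lemma}

\begin{proof}
Let $\tau<0$ be a regular value of $u$. The set $\{u\leq\tau\}$ is compact in $D$ and has smooth boundary. Put $I_j(\tau)=\int_{\{u<\tau\}}\theta_u^j\wedge\theta^{p-j}$. Since $S$ is closed, Stokes' theorem gives
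\[I_{k+1}(\tau)-I_k(\tau)=\int_{\{u=\tau\}}\dc u\wedge S.\]
The right-hand side is nonnegative because $\dd u\wedge\dc u\wedge S\geq0$. This holds for every $k$, so
\[0\leq I_0(\tau)\leq\dots\leq I_p(\tau)\leq N.\]
The first inequality follows by letting $\tau$ tend to $0$. For the second one, the coarea formula and Sard's theorem give
\[\int_M\dd g\wedge\dc g\wedge S=\frac1{\sigma^2}\int_{-\sigma}^0\bigl(I_{k+1}(\tau)-I_k(\tau)\bigr)\,\dd\tau\leq\frac N\sigma.\qedhere\]
\end{proof}

We will combine this estimate with the following form of the Cauchy--Schwarz inequality, taken from \cite{Pop16}.

\begin{lemma}[Popovici]\label{CS}
Let $U$ be a complex manifold of dimension $p\geq1$. Let $\vartheta>0$ and $\omega\geq0$ be $(1,1)$-forms on $U$, and let $\Omega\geq0$ be a compactly supported $(p-1,p-1)$-form. If $\vartheta^p\geq h\,\omega\wedge\Omega$ for a continuous function $h\geq0$, then
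\[\left(\int_U\vartheta\wedge\Omega\right)\left(\int_{\operatorname{supp}\Omega}\vartheta^{p-1}\wedge\omega\right)\geq\frac1p\left(\int_U\sqrt h\;\omega\wedge\Omega\right)^2.\]
\end{lemma}

\begin{proof}
The trace of $\omega$ with respect to $\vartheta$ is the function $t=p\,\vartheta^{p-1}\wedge\omega/\vartheta^p$, and $\omega\leq t\vartheta$. Hence $\omega\wedge\Omega\leq t\,\vartheta\wedge\Omega$. Identifying forms of top degree with their densities, we obtain
\[(\vartheta\wedge\Omega)\,(\vartheta^{p-1}\wedge\omega)\geq\frac1p\,\vartheta^p\,(\omega\wedge\Omega)\geq\frac hp\,(\omega\wedge\Omega)^2.\]
Take square roots, integrate, and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A Morse inequality}

We need a special case of the subsolution theorem \cite[Thm.~1.1]{GL10}. It requires no convexity of the boundary. (For $p=1$, the equation is semilinear and the result is classical.)

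\begin{theorem}[Guan--Li]\label{dirichlet}
Let $D$ be a relatively compact domain with nonempty smooth boundary in a $p$-dimensional K\"ahler manifold $(M,\theta)$. Let $\mu$ be a smooth positive volume form on $\overline D$, and let $\varepsilon>0$. Suppose that $v\in C^\infty(\overline D)$ vanishes on $\partial D$ and satisfies $\theta_v>0$ and $\theta_v^p\geq e^{\varepsilon v}\mu$ on $\overline D$. Then there exists $u\in C^\infty(\overline D)$ that vanishes on $\partial D$ and satisfies $\theta_u>0$ and $\theta_u^p=e^{\varepsilon u}\mu$.
\end{theorem}

The next proposition is the main step of the paper. What matters is that the constant in its conclusion depends neither on $U$ nor on the size of $\lambda$.

\begin{proposition}\label{morse}
Let $M$ be a connected weakly complete manifold of dimension $p\geq1$. Let $\theta$ be a K\"ahler form, $\omega\geq0$ a real $(1,1)$-form, and $\lambda$ a real $1$-form on $M$ such that
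\[(\theta+\dd\lambda)^{1,1}\geq\omega.\]
Then every open set $U\Subset M$ carries a quasi-plurisubharmonic function $\psi$ satisfying
\[\theta+\ddc\psi\geq\frac1{8p}\,\omega.\]
\end{proposition}

We deduce it by duality from the following lemma, in which $L^1$-norms are taken with respect to $\theta^p$.

\begin{lemma}\label{test forms}
In the setting of Proposition~\ref{morse}, there exists a constant $C_0$ with the following property. For every $(p-1,p-1)$-form $\Omega\geq0$ with compact support in $U$, there is a smooth function $u$ on $U$ such that
\[\|u\|_{L^1(U)}\leq C_0\qquad\text{and}\qquad\int_U\theta_u\wedge\Omega\geq\frac1{8p}\int_U\omega\wedge\Omega.\]
\end{lemma}

\begin{proof}
Put $f=\omega\wedge\Omega$. If $f=0$, we take $u=0$. Otherwise, we rescale $\Omega$ so that $\int f=1$.

We will use a standard compactness property: on a connected manifold, a sequence of nonpositive functions $u_j$ with $\theta_{u_j}\geq0$ either tends to $-\infty$ locally uniformly or has a subsequence that converges in $L^1_{\mathrm{loc}}$.

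Suppose first that $M$ is compact, and put $A=\int_M\theta^p$. By Yau's theorem \cite{Yau78}, there is a smooth function $u$ with $\theta_u>0$, $\theta_u^p=(\theta^p+Af)/2$ and $\max u=0$. Its $L^1$-norm is bounded independently of $\Omega$. Moreover,
\[\int_M\theta_u^{p-1}\wedge\omega\leq\int_M\theta_u^{p-1}\wedge(\theta+\dd\lambda)=A.\]
Lemma~\ref{CS}, with $h=A/2$, gives $\int\theta_u\wedge\Omega\geq1/(2p)$. From now on, we assume that $M$ is not compact.

\emph{Step 1: data independent of $\Omega$.} Choose a connected open set $U'$ with $U\Subset U'\Subset M$, and a continuous plurisubharmonic exhaustion $\rho$ of $M$ with $\rho\leq-1$ on $U'$. Put $K=\{\rho\leq2\}$, and fix $s\geq2$ such that
\begin{equation}\label{choice of s}
4i\,\lambda^{1,0}\wedge\lambda^{0,1}\leq s\,\theta\quad\text{on }K.
\end{equation}
Lemma~\ref{richberg} gives a smooth function $\rho_0$ such that $s\rho-1\leq\rho_0\leq s\rho$ and such that $\Theta=\theta+\ddc\rho_0$ is positive. We put $A=\int_K\Theta^p$.

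\emph{Step 2: a Dirichlet problem.} Let $\varepsilon>0$ be a number to be chosen at the end, and define $\eta\in(0,1)$ by $(1-\eta)^p=e^{-\varepsilon/2}$. For every $R>0$, Lemma~\ref{richberg} and Sard's theorem give a smooth function $w$ such that
\[|w-R(\rho-3/2)|\leq1,\qquad\ddc w\geq-\eta\,\Theta,\]
and such that $0$ is a regular value of $v=\rho_0+w$.

Take $R>2s+2$. Then $v<0$ on $\{\rho\leq1\}$ and $v>0$ on $\{\rho\geq2\}$. Let $D$ be the connected component of $\{v<0\}$ containing $U'$. It is contained in $K$. Its boundary is smooth, nonempty, and contained in $\{\rho>1\}$, where $\rho_0\geq1$.

We have $w\leq-1$ on $\overline D$. Indeed, $w\leq-\rho_0\leq-1$ at the points where $\rho\geq1$, and $w\leq1-R/2$ at the others. The form $f$ is supported in $U$, where $w\leq1-5R/2$. Consequently, if $R$ is large enough, then on $\overline D$ we have $\theta_v\geq(1-\eta)\Theta>0$ and
\[\theta_v^p\geq e^{-\varepsilon}\Theta^p+(e^{-\varepsilon/2}-e^{-\varepsilon})\Theta^p\geq e^{\varepsilon w}(\Theta^p+Af).\]
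We may therefore apply Theorem~\ref{dirichlet} with $\mu=e^{-\varepsilon\rho_0}(\Theta^p+Af)$. We obtain $u\in C^\infty(\overline D)$ such that
\begin{equation}\label{MA}
\theta_u>0,\qquad\theta_u^p=e^{\varepsilon(u-\rho_0)}(\Theta^p+Af),\qquad u|_{\partial D}=0.
\end{equation}

The function $u-\rho_0$ is negative on $\partial D$. If it attains its maximum at an interior point, then $\theta_u\leq\Theta$ at that point, and \eqref{MA} shows that the maximum is nonpositive. Thus $u\leq\rho_0$ on $D$. It follows that
\[N:=\int_D\theta_u^p\leq2A\qquad\text{and}\qquad\sigma:=-\sup_Uu\geq s.\]
Let $g$ be the function attached to $u$ and $\sigma$ in Lemma~\ref{mass}. It is supported in $K$ and equals $1$ on $U$.

\emph{Step 3: the $L^1$-bound.} Since $M$ is connected and not compact, Poincar\'e's inequality holds for Lipschitz functions supported in $K$. Hence there is a constant $c>0$, depending only on $\theta$, $U$ and $K$, such that
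\[c\leq\int_M\dd g\wedge\dc g\wedge\theta^{p-1}\leq\frac{2A}\sigma,\]
where the second inequality is Lemma~\ref{mass} for $k=0$. Thus $\sup_Uu\geq-2A/c$, while $u\leq\rho_0\leq0$ on $U'$. The compactness property, applied on $U'$, bounds $\|u\|_{L^1(U)}$ by a constant $C_0$ that depends neither on $\Omega$ nor on $\varepsilon$.

\emph{Step 4: the mixed mass.} Let $S=\theta_u^{p-1}$. The hypothesis on $\lambda$ and Stokes' theorem give
\[\int_U\omega\wedge S\leq\int_Mg\,(\theta+\dd\lambda)\wedge S=\int_Mg\,\theta\wedge S-\int_M\dd g\wedge\lambda\wedge S.\]
The first term on the right is at most $N$, by Lemma~\ref{mass}. To bound the second one, we apply the Cauchy--Schwarz inequality to the semipositive Hermitian form $(\xi,\zeta)\mapsto\int i\,\xi\wedge\bar\zeta\wedge S$ on $(1,0)$-forms. Using \eqref{choice of s} and Lemma~\ref{mass}, we find
\begin{align*}
\left|\int_M\dd g\wedge\lambda\wedge S\right|
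&\leq2\left(\int_M\dd g\wedge\dc g\wedge S\right)^{1/2}\left(\int_{\{u<0\}}i\,\lambda^{1,0}\wedge\lambda^{0,1}\wedge S\right)^{1/2}\\
&\leq(N/\sigma)^{1/2}(sN)^{1/2}\leq N.
\end{align*}
Therefore $\int_U\theta_u^{p-1}\wedge\omega\leq2N\leq4A$.

\emph{Step 5: conclusion.} Since $\rho_0\leq0$ on $U$, equation \eqref{MA} gives $\theta_u^p\geq Ae^{\varepsilon u}f$ there. Lemma~\ref{CS} and Step~4 then yield
\[\int_U\theta_u\wedge\Omega\geq\frac1{4p}\left(\int_Ue^{\varepsilon u/2}f\right)^2.\]
By Step~3 and the inequality $e^x\geq1+x$,
\[\int_Ue^{\varepsilon u/2}f\geq1-\frac\varepsilon2\,C_0\max(f/\theta^p).\]
As $C_0$ does not depend on $\varepsilon$, we can choose $\varepsilon$ so that the right-hand side is at least $1/\sqrt2$. This finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{morse}]
Give the space of real $(1,1)$-currents on $U$ its weak topology. Let $\mathcal K$ be the set of the currents
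\[\theta-\frac1{8p}\,\omega+\ddc\nu,\]
where $\nu$ is a signed measure on $U$ of total variation at most $C_0$. This set is convex and compact. Suppose that it does not meet the closed convex cone of positive currents. By the Hahn--Banach theorem, some compactly supported real $(p-1,p-1)$-form $\Omega$ is nonnegative on this cone and negative on $\mathcal K$. The first condition means that $\Omega\geq0$, and the second one then contradicts Lemma~\ref{test forms}.

Hence $\theta+\ddc\nu\geq\omega/(8p)$ for some measure $\nu$. A distribution satisfying this inequality is represented by a quasi-plurisubharmonic function.
\end{proof}

\section{The K\"ahler cone}
\subsection{Induction on analytic subsets}

We now turn the singular potentials of Proposition~\ref{morse} into smooth ones. The induction and the gluing follow Demailly and P\u{a}un \cite[\S3]{DP04}.

We use resolution of singularities in the following form. Let $(X,\omega)$ be a weakly complete K\"ahler manifold, let $b'<b$, and let $Z$ be a closed analytic subset of $X_b$. By Hironaka's theorem (see \cite{BM97}), finitely many blow-ups with smooth centers lying over the singular locus of $Z$ make its strict transform smooth over a neighborhood of $K_{b'}$. Subtracting small multiples of the exceptional divisors from the pullback of $\omega$ gives a K\"ahler class there, as in \cite[Lem.~3.5]{DP04}. Restricting to the strict transform, we obtain:
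\begin{enumerate}
\item a proper surjective holomorphic map $\pi\colon M\to Z\cap X_{b'}$, where $M$ is a disjoint union of connected complex manifolds of dimension at most $\dim Z$;
\item a nowhere dense analytic subset $F\subset M$ with $F=\pi^{-1}(\pi(F))$, outside of which $\pi$ is an isomorphism onto its image;
\item a K\"ahler form $\gamma$ on $M$ and a continuous quasi-plurisubharmonic function $\psi_0\colon M\to[-\infty,\infty)$ such that $\psi_0^{-1}(-\infty)=F$ and $\pi^*\omega+\ddc\psi_0\geq\gamma$.
\end{enumerate}

\begin{proposition}\label{step}
Let $X$ be a weakly complete manifold of dimension $n\geq1$, and put $\delta=1/(32n)$. Let $\theta$ and $\omega$ be K\"ahler forms on $X$ such that $(\theta+\dd\lambda)^{1,1}\geq\omega$ for some real $1$-form $\lambda$. Then $\beta=\theta-\delta\omega$ is K\"ahler near every compact subset of $X$.
\end{proposition}

\begin{proof}
We prove the following statement by induction on $d$: for all $a<b$ and every closed analytic subset $Z\subset X_b$ of dimension at most $d$, the form $\beta$ is K\"ahler near $Z\cap K_a$. The proposition is the case $Z=X_b$. For $d=-1$, the set $Z$ is empty and there is nothing to prove. Let $d\geq0$, choose $a<a'<b'<b$, and take $\pi$, $F$, $\gamma$ and $\psi_0$ as above.

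\emph{A singular potential on $Z$.} Let $U\Subset M$ be an open neighborhood of the compact set $\pi^{-1}(K_{a'})$. The K\"ahler form $\pi^*\theta+\delta\gamma$, the semipositive form $\pi^*\omega$ and the $1$-form $\pi^*\lambda$ satisfy the hypothesis of Proposition~\ref{morse} on each connected component of $M$ of positive dimension. Since $1/(8n)=4\delta$, we obtain a quasi-plurisubharmonic function $\psi_1$ on $U$ with
\[\pi^*\theta+\delta\gamma+\ddc\psi_1\geq4\delta\,\pi^*\omega.\]
(On components of dimension zero, such inequalities are vacuous.) Adding the inequality $2\delta\,\ddc\psi_0\geq2\delta(\gamma-\pi^*\omega)$, we get
\[\pi^*(\theta-2\delta\omega)+\ddc(\psi_1+2\delta\psi_0)\geq\delta\gamma.\]
By Proposition~\ref{regularization}, there exist a nowhere dense analytic subset $E$ of $\pi^{-1}(X_{a'})$ and a continuous function $\psi_2\colon\pi^{-1}(X_{a'})\to[-\infty,\infty)$ that equals $-\infty$ exactly on $E$ and is strictly $\pi^*(\theta-2\delta\omega)$-plurisubharmonic elsewhere. Then $\psi_2+\delta\psi_0$ equals $-\infty$ exactly on $E\cup F$ and is strictly $\pi^*\beta$-plurisubharmonic elsewhere.

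By Remmert's theorem, $Z_1=\pi(E\cup F)\cap X_{a'}$ is an analytic subset of $X_{a'}$ of dimension at most $d-1$. Since $\pi$ is proper, $\psi_2+\delta\psi_0$ descends to a continuous function
\[\psi\colon Z\cap X_{a'}\to[-\infty,\infty)\]
with $\psi^{-1}(-\infty)=Z_1$. Outside $Z_1$, the space $Z\cap X_{a'}$ is smooth and $\psi$ is strictly $\beta$-plurisubharmonic on it.

\emph{Gluing.} Put $K=Z\cap K_a$. By the induction hypothesis, there are a smooth function $u_0$ on $X$ and an open neighborhood $V_0\Subset X$ of $Z_1\cap K_a$ such that $\beta+\ddc u_0>0$ on $V_0$. The function $\psi$ is bounded on the compact set $K\setminus V_0$. After subtracting a constant from $u_0$, we may thus assume that $u_0<\psi$ on $K\setminus V_0$. The set
\[K'=\{x\in K\mid\psi(x)\geq u_0(x)\}\]
is compact and disjoint from $Z_1$.

Around a point of $K'$, choose coordinates $z=(z',z'')$ on a ball $\{|z|<2\}$ contained in $X_{a'}\setminus Z_1$, such that $Z=\{z''=0\}$. Write $\beta=\ddc h$ on this ball. For small $\varepsilon>0$, the continuous function
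\[(h+\psi)(z',0)+|z''|^2-h(z)+\varepsilon\bigl(\tfrac12-|z|^2\bigr)\]
is strictly $\beta$-plurisubharmonic on the unit ball. Along $Z$, it is greater than $\psi$ where $|z|<1/2$ and smaller than $\psi$ where $|z|=1$. Finitely many of the balls $\{|z|<1/2\}$ cover $K'$. Denote by $V_1,\dots,V_m$ the corresponding unit balls and by $u_1,\dots,u_m$ the corresponding functions.

Let $x\in K$. There is an index $j\in\{0,\dots,m\}$ with $x\in V_j$ and $u_j(x)>\psi(x)$: we can take some $j\geq1$ if $x\in K'$, and $j=0$ otherwise. On the other hand, $u_i(x)<\psi(x)$ whenever $x\in\partial V_i$. It follows that the function
\[y\mapsto\max\{u_i(y)\mid y\in V_i\}\]
coincides near $x$ with the maximum of those $u_j$ for which $x\in V_j$. It is therefore continuous and strictly $\beta$-plurisubharmonic on a neighborhood of $K$ in $X$. Hence $\beta$ is K\"ahler near $K$.
\end{proof}

\subsection{The numerical criterion}

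Because $\delta$ depends only on the dimension, Proposition~\ref{step} can be iterated.

\begin{theorem}\label{main}
Let $X$ be a weakly complete K\"ahler manifold and let $\alpha$ be a closed real $(1,1)$-form on $X$. The following conditions are equivalent:
\begin{enumerate}
\item $\langle T,\alpha\rangle>0$ for every nonzero positive cycle $T$ on $X$;
\item $\alpha$ is K\"ahler near every compact subset of $X$;
\item $\alpha+\ddc\varphi$ is a K\"ahler form for some $\varphi\in C^\infty(X,\R)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may suppose that $n=\dim X\geq1$. Condition (3) implies (1), since $\langle T,\alpha\rangle=\langle T,\alpha+\ddc\varphi\rangle$.

Assume (1), and fix $b\in\R$. By Lemma~\ref{duality}, there are a real $1$-form $\lambda$ and a K\"ahler form $\omega$ on $X$ such that $(\alpha+\dd\lambda)^{1,1}\geq\omega$ on $K_b$. Let $I$ be the set of real numbers $t$ such that $\alpha+t\omega$ is K\"ahler near $K_c$ for every $c<b$. This set contains all large $t$, and it contains $[t,\infty)$ whenever it contains $t$.

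Let $t\in I$ be nonnegative, and let $c<c'<b$. Choose $\varphi$ such that $\theta=\alpha+t\omega+\ddc\varphi$ is positive on $K_{c'}$. On the weakly complete manifold $X_{c'}$, we have
\[\bigl(\theta+\dd(\lambda-\dc\varphi)\bigr)^{1,1}=(\alpha+\dd\lambda)^{1,1}+t\omega\geq\omega.\]
Proposition~\ref{step} shows that $\theta-\delta\omega$ is K\"ahler near $K_c$, where $\delta=1/(32n)$. Hence $t-\delta\in I$. After finitely many steps we reach a negative element of $I$, so $0\in I$. As $b$ is arbitrary, this proves (2).

Assume (2), and normalize the exhaustion so that $\rho\geq0$. For each integer $j\geq0$, choose a smooth function $\varphi_j$ with $\alpha+\ddc\varphi_j>0$ on $K_{j+2}$. Put $u_j=\varphi_j+C_j(\rho-j)$, where the constants $C_j>0$ are chosen successively so large that, for $j\geq1$,
\[u_j<u_{j-1}\ \text{ on }K_{j-1}\qquad\text{and}\qquad u_j>u_{j-1}\ \text{ on }\{\rho=j+1\}.\]
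The function $u_j$ is strictly $\alpha$-plurisubharmonic on $X_{j+2}$. Define
\[u(x)=\sup\{u_j(x)\mid x\in X_{j+2}\}.\]
By the first inequality, the indices $j>k$ do not contribute on $X_k$. By the second one, the index $j$ does not contribute near $\{\rho=j+2\}$. Thus $u$ is locally the maximum of finitely many continuous strictly $\alpha$-plurisubharmonic functions. Lemma~\ref{richberg} now gives (3).
\end{proof}

On commutative Lie groups, the criterion reduces to linear algebra.

\begin{example}\label{quasi-tori}
Let $X=V/\Lambda$ be the quotient of a finite-dimensional complex vector space by a discrete subgroup. Denote by $\Lambda_\R$ the real span of $\Lambda$, and put $W=\Lambda_\R\cap i\Lambda_\R$. The square of a Euclidean norm on $V/\Lambda_\R$ defines a plurisubharmonic exhaustion $\rho$ of $X$, and the kernel of $\ddc\rho$ is $W$.

A positive cycle $T$ satisfies $\langle T,\ddc\rho\rangle=0$, so it is directed by $W$. Conversely, each nonzero $w\in W$ defines the nonzero positive cycle
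\[\eta\mapsto\int_{\Lambda_\R/\Lambda}\eta(w,iw),\]
where the integral is taken against the Haar measure. Now, a closed real $(1,1)$-form $\alpha$ is cohomologous in de Rham cohomology to a translation-invariant $2$-form $Q$. Theorem~\ref{main} says that $\alpha$ is $\ddc$-cohomologous to a K\"ahler form exactly when $Q(w,iw)>0$ for all nonzero $w\in W$. This is the familiar Riemann condition for quasi-abelian varieties; compare \cite{Tak98b}.

For $X=(\C^\times)^2/\langle(2,3)\rangle$, the line $W$ is spanned by $(\log2,\log3)$ and meets $\Lambda$ in a group of rank one. A compact curve in $X$ would be a translate of the image of $W$, which is not compact. So $X$ has nonzero positive cycles but no compact curves.
\end{example}

The next example shows that some convexity is necessary.

\begin{example}\label{punctured plane}
The manifold $X=\C^2\setminus\{0\}$ has no nonzero positive cycles, because $\ddc|z|^2>0$. Consider the Bochner--Martinelli form
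\[\xi=\frac{\bar z_1\,\dd\bar z_2-\bar z_2\,\dd\bar z_1}{|z|^4},\]
which is $\bar\partial$-closed but not $\bar\partial$-exact. The form $\alpha=\dd(\xi+\bar\xi)$ is of type $(1,1)$. If $\alpha+\ddc\varphi$ were a K\"ahler form, it would extend to a closed positive current on $\C^2$ by \cite{Har74}, and we would have $\alpha=\ddc\psi$ for a smooth real function $\psi$ on $X$. Since $X$ is simply connected, $\xi+\bar\xi-\dc\psi$ would be exact. Its $(0,1)$-part would then show that $\xi$ is $\bar\partial$-exact, a contradiction.
\end{example}

\subsection{Line bundles and pluriharmonic currents}

A holomorphic line bundle is \emph{positive} if it has a smooth Hermitian metric whose curvature form is K\"ahler.

\begin{corollary}\label{line bundles}
Let $L$ be a holomorphic line bundle on a weakly complete K\"ahler manifold $X$. The following conditions are equivalent:
\begin{enumerate}
\item $L$ is positive;
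\item the class $c_1(L)\in\mathrm{H}^2(X,\R)$ is represented by a closed real $2$-form $\eta$ with $\eta^{1,1}>0$;
\item $\langle T,c_1(L)\rangle>0$ for every nonzero positive cycle $T$.
\end{enumerate}
In particular, the positivity of $L$ depends only on its real Chern class.
\end{corollary}

\begin{proof}
The implications from (1) to (2) and from (2) to (3) are immediate. Assume (3), and let $\alpha$ be the curvature form of a Hermitian metric $h$ on $L$, so that $\alpha$ represents $2\pi c_1(L)$. Theorem~\ref{main} gives a smooth function $\varphi$ with $\alpha+\ddc\varphi>0$. This form is the curvature of $e^{-\varphi}h$.
\end{proof}

We end with the dual formulation of Theorem~\ref{main}, which also keeps track of supports.

\begin{corollary}\label{pluriharmonic}
Let $X$ be a weakly complete K\"ahler manifold. Let $T$ be a positive current of bidimension $(1,1)$ supported in $K_c$, with $\ddc T=0$. Then there exists a positive cycle $T'$ supported in $K_c$ such that $\langle T,\alpha\rangle=\langle T',\alpha\rangle$ for every closed real $(1,1)$-form $\alpha$ on $X$. In particular, $T$ vanishes on all exact $(1,1)$-forms.
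\end{corollary}

\begin{proof}
Fix a K\"ahler form $\omega$. We may assume that $\langle T,\omega\rangle=1$. Let $\mathcal C$ be the set of positive cycles $T'$ supported in $K_c$ with $\langle T',\omega\rangle=1$. It is convex and weakly compact, and so is its image in the dual of the space of closed real $(1,1)$-forms.

Suppose that the image of $T$ does not lie in the image of $\mathcal C$. By the Hahn--Banach theorem, there are a closed real $(1,1)$-form $\alpha$ and a real number $t$ such that
\[\langle T,\alpha\rangle<t\qquad\text{and}\qquad\langle T',\alpha\rangle>t\quad\text{for all }T'\in\mathcal C.\]
(If $\mathcal C$ is empty, take $\alpha=0$ and $t=1$.) The form $\beta=\alpha-t\omega$ is then negative on $T$ and positive on every nonzero positive cycle supported in $K_c$. By Lemma~\ref{duality}, some form $(\beta+\dd\lambda)^{1,1}$ is positive on $K_c$, hence on $X_b$ for some $b>c$. So $\beta$ is positive on all nonzero positive cycles of $X_b$. Theorem~\ref{main}, applied to $X_b$, gives a smooth function $\varphi$ with $\beta+\ddc\varphi>0$ on $X_b$. It follows that
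\[\langle T,\beta\rangle=\langle T,\beta+\ddc\varphi\rangle>0,\]
a contradiction.
\end{proof}

\appendix
\section{Regularization of quasi-plurisubharmonic functions}

Both results of this appendix are known. The second one is usually stated for compact manifolds, so we prove the version that we use.

\subsection{Continuous functions}

We use Richberg's theorem \cite{Ric68} in the following form; see \cite[Lem.~2.15]{Dem92} and \cite[Thm.~I.5.21]{Dem12}.

\begin{lemma}[Richberg]\label{richberg}
Let $\beta$ be a real $(1,1)$-form on a complex manifold, let $u$ be a continuous strictly $\beta$-plurisubharmonic function, and let $\varepsilon>0$. There exists a smooth function $\tilde u$ such that $u\leq\tilde u\leq u+\varepsilon$ and $\beta+\ddc\tilde u>0$.
\end{lemma}

\subsection{Attenuation of singularities}

The following statement is a weak form of Demailly's regularization theorem \cite{Dem92}. The proof combines Kiselman's minimum principle \cite{Kis78} with a comparison between charts as in \cite{BK07}.

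\begin{proposition}\label{regularization}
Let $U$ be a complex manifold with a Hermitian form $\gamma$ and a real $(1,1)$-form $\beta$. Suppose that $\beta+\ddc\psi\geq\gamma$ for some quasi-plurisubharmonic function $\psi$. Then every compact set $L\subset U$ has an open neighborhood $U'$ with a nowhere dense analytic subset $E\subset U'$ and a continuous function $\psi'\colon U'\to[-\infty,\infty)$ that equals $-\infty$ exactly on $E$ and is strictly $\beta$-plurisubharmonic on $U'\setminus E$.
\end{proposition}

\begin{proof}
Choose finitely many coordinate balls $\{|z_i|<3\}\Subset U$ such that the union $U'$ of the balls $\{|z_i|<1/2\}$ contains $L$. We take them so small that each one carries a smooth function $g_i$ with
\[\beta-\gamma\leq\ddc g_i\leq\beta-\gamma/2.\]
Then $\psi+g_i$ is plurisubharmonic. Put $B_i=\{|z_i|<1\}$.

Denote by $\nu(x)$ the Lelong number of $\psi$ at $x$. By Siu's theorem \cite{Siu74}, the sets $\{\nu\geq c\}$ with $c>0$ are analytic and nowhere dense. A decreasing sequence of analytic subsets is stationary on each compact set. Hence the values of $\nu$ on a compact set contain no strictly increasing sequence, and $\nu$ takes only countably many values. Let $c\in(0,1)$ be a small number that is not one of them, and put $E=\{\nu\geq c\}\cap U'$.

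For $|z_i(x)|<2$ and $0<r<1$, let $V_i(x,r)$ be the maximum of $\psi+g_i$ on the closed ball of radius $r$ around $x$ in the $i$-th chart. This function is continuous, it is convex in $\log r$, and $V_i(x,r)/\log r$ tends to $\nu(x)$ as $r\to0$. Moreover, $V_i(x,e^{\operatorname{Re}\zeta})$ is plurisubharmonic in $(x,\zeta)$. Define
\[\psi_i(x)=\inf_{0<r<c}\bigl(V_i(x,r)-c\log r\bigr)-g_i(x).\]
By Kiselman's minimum principle, $\psi_i+g_i$ is plurisubharmonic, so $\beta+\ddc\psi_i\geq\gamma/2$.

If $\nu(x)>c$, then $\psi_i(x)=-\infty$, and $\psi_i$ is continuous at $x$ because it is upper semicontinuous. If $\nu(x)<c$, there are $r'<r''<c$ such that the slope of $V_i(x,\cdot)$ between $r'$ and $r''$, in the variable $\log r$, is smaller than $c$. This remains true at nearby points. By convexity, the infimum at those points may be taken over $[r',c]$. Thus $\psi_i$ is finite and continuous near $x$.

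There is a constant $\Lambda\geq1$ such that, for $x\in\overline B_i\cap\overline B_j$ and small $r$, the ball of radius $r/\Lambda$ around $x$ in the $i$-th chart lies in the ball of radius $r$ around $x$ in the $j$-th chart. As the $g_i$ are smooth, this gives
\[V_i(x,r/\Lambda)-g_i(x)\leq V_j(x,r)-g_j(x)+Cr\]
for a constant $C>0$. For small $c$, we deduce that
\[\psi_i\leq\psi_j+C_1c\quad\text{on }\overline B_i\cap\overline B_j,\]
where $C_1=C+\log\Lambda$ does not depend on $c$. For $x\in U'$, define
\[\psi'(x)=\max\bigl\{\psi_i(x)-2C_1c\,|z_i(x)|^2\bigm|x\in B_i\bigr\}.\]

Suppose that $x\in U'\setminus E$ lies on $\partial B_i$, and choose $j$ with $|z_j(x)|<1/2$. Then
\[\psi_i(x)-2C_1c\leq\psi_j(x)-C_1c<\psi_j(x)-2C_1c\,|z_j(x)|^2,\]
so the index $i$ does not contribute near $x$. Consequently, $\psi'$ is locally on $U'\setminus E$ the maximum of a fixed finite family of continuous functions. If $c$ is small enough, each of them satisfies $\beta+\ddc(\,\cdot\,)\geq\gamma/4$, and so does $\psi'$. Finally, $\psi'$ tends to $-\infty$ along $E$, since every $\psi_i$ does.
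\end{proof}

\begin{thebibliography}{Dem12}

\bibitem[BK07]{BK07} Z. B\l ocki and S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007), 2089--2093.

\bibitem[BM97]{BM97} E. Bierstone and P. Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997), 207--302.

\bibitem[Buc99]{Buc99} N. Buchdahl, \emph{On compact K\"ahler surfaces}, Ann. Inst. Fourier 49 (1999), 287--302.

\bibitem[Chi16]{Chi16} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016), 603--615.

\bibitem[Dem92]{Dem92} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992), 361--409.

\bibitem[Dem12]{Dem12} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, version of 2012.

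\bibitem[DP04]{DP04} J.-P. Demailly and M. P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004), 1247--1274.

\bibitem[GL10]{GL10} B. Guan and Q. Li, \emph{Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. 225 (2010), 1185--1223.

\bibitem[Gra62]{Gra62} H. Grauert, \emph{\"Uber Modifikationen und exzeptionelle analytische Mengen}, Math. Ann. 146 (1962), 331--368.

\bibitem[Har74]{Har74} R. Harvey, \emph{Removable singularities for positive currents}, Amer. J. Math. 96 (1974), 67--78.

\bibitem[HL83]{HL83} R. Harvey and H. B. Lawson, \emph{An intrinsic characterization of K\"ahler manifolds}, Invent. Math. 74 (1983), 169--198.

\bibitem[Kis78]{Kis78} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978), 137--148.

\bibitem[Kle66]{Kle66} S. Kleiman, \emph{Toward a numerical theory of ampleness}, Ann. of Math. 84 (1966), 293--344.

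\bibitem[KT99]{KT99} H. Kazama and S. Takayama, \emph{$\partial\bar\partial$-problem on weakly $1$-complete K\"ahler manifolds}, Nagoya Math. J. 155 (1999), 81--94.

\bibitem[Lam99]{Lam99} A. Lamari, \emph{Courants k\"ahl\'eriens et surfaces compactes}, Ann. Inst. Fourier 49 (1999), 263--285.

\bibitem[Pop16]{Pop16} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016), 649--655.

\bibitem[Ric68]{Ric68} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.

\bibitem[Sib18]{Sib18} N. Sibony, \emph{Levi problem in complex manifolds}, Math. Ann. 371 (2018), 1047--1067.

\bibitem[Siu74]{Siu74} Y.-T. Siu, \emph{Analyticity of sets associated to Lelong numbers and the extension of closed positive currents}, Invent. Math. 27 (1974), 53--156.

\bibitem[Sul76]{Sul76} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. 36 (1976), 225--255.

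\bibitem[Tak98a]{Tak98a} S. Takayama, \emph{Adjoint linear series on weakly $1$-complete K\"ahler manifolds I: global projective embedding}, Math. Ann. 311 (1998), 501--531.

\bibitem[Tak98b]{Tak98b} S. Takayama, \emph{Adjoint linear series on weakly $1$-complete K\"ahler manifolds II: Lefschetz type theorem on quasi-abelian varieties}, Math. Ann. 312 (1998), 363--385.

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\end{thebibliography}

\end{document}
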